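\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bA}{\mathbb A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathrm i}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title{Periodic and quasiperiodic solutions of nonlinear wave and
Schr\"odinger equations on arbitrary surfaces}
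\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an abstract theorem giving Cantor families of smooth periodic
solutions of $\ddot u+Au+g(x,u^2)u=0$, and of two-frequency quasiperiodic
solutions of $\im\dot\psi=A\psi+g(x,|\psi|^2)\psi$, with no gap or
clustering condition on the spectrum of $A$. Besides a nonresonance
condition of Lyapunov type and a twist condition, the only spectral
hypothesis is that $A$ has $O(E)$ eigenvalues below $E$. The result applies
to (i) the Laplacian on any closed surface; (ii) the Dirichlet Laplacian on
any bounded planar domain; (iii) the plate equation on any closed manifold of
dimension at most four. The proof shows that, for most frequencies, the
linearized equation has in each dyadic range of time harmonics a short
stretch which its solutions cannot cross, and that this is enough for a
Newton scheme.
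\end{abstract}

\section{Introduction}

We look for recurrent solutions of the equations
\begin{align}
\im\partial_t\psi&=A\psi+g(x,|\psi|^2)\psi\ ,\label{NLS}\\
\partial_t^2u&+Au+g(x,u^2)u=0\ ,\label{NLW}
\end{align}
where $A$ is a selfadjoint operator on $L^2(M)$ with eigenvalues
$\lambda_1\le\lambda_2\le\dots$, and $g(x,\cdot)$ is analytic and vanishes at
the origin. We show that the linear oscillations of two modes of
\eqref{NLS}, or of one mode of \eqref{NLW}, continue to quasiperiodic,
respectively periodic, solutions of the nonlinear equation, for a set of
frequencies of asymptotically full measure. This is a small divisor problem.
The new point is that we solve it knowing nothing about the high eigenvalues
except the bound
\begin{equation}\label{weyl}
\#\{j:\lambda_j\le E\}\le CE\ ,\qquad E\ge1\ ,
\end{equation}
and nothing about the localization of the eigenfunctions.

The main applications are to the cases where
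\begin{itemize}
\item[(i)] $M$ is a closed surface with an arbitrary metric, for instance
one with chaotic geodesic flow, and $A=-\Delta+q(x)$;
\item[(ii)] $M$ is an arbitrary bounded open subset of the plane, and
$A=-\Delta+q(x)$ with Dirichlet conditions.
\end{itemize}
In particular Lyapunov's center theorem holds, on a Cantor set, for a
nonlinear membrane of any shape. When the data are smooth, all the Sobolev
norms of the solutions that we construct are bounded for all times. To our
knowledge these are the first existence results of KAM type for equations
with a local nonlinearity on a general manifold or domain of dimension two.

Our starting point is the paper \cite{BGMR} of Bambusi, Gr\'ebert, Maspero
and Robert on linear equations with time dependent coefficients. They weaken
the gap conditions used in earlier work, and allow the differences of the
eigenvalues to be dense. They still need $A$ to be built from commuting
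operators with integer spectrum, up to a shift. Some structure of this kind
is also behind the construction of invariant tori for nonlinear equations in
higher dimension. We remove it altogether in dimension two, when there is one
frequency besides the one due to gauge invariance.

Here is the idea of the proof. After a Fourier expansion in time, the
linearized operator is a chain indexed by the harmonic $k$. The site $k$
carries an operator $A-e_k$, where $e_k$ is linear in $k$ for \eqref{NLS} and
quadratic for \eqref{NLW}. The usual approach is to prove that the small
eigenvalues of these operators form well separated clusters. Under
\eqref{weyl} a positive proportion of the sites can be nearly singular, and
we have no such separation. We observe that a Newton scheme needs much less.
It is enough to have a polynomial bound on the truncated inverse, and
\emph{one} short interval in each range $2N<k<3N$ across which the Green
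function decays. We call such an interval a barrier.

Barriers are produced differently for the two equations. For \eqref{NLW}, a
given pair of eigenfunctions can be resonant at two nearby sites only for
very few values of $k$. Together with Bessel's inequality, this shows that
nearby singular sites are almost never coupled. For \eqref{NLS} there is no
such gain. We then bound the logarithm of the Green function of a box on
average over the energy, and obtain a barrier for half of the energies. The
Poisson summation formula shows that, for most frequencies, the progression
$e_k$ meets this set of energies.

\vskip10pt
The theory of invariant tori for PDEs began in one space dimension, with
Kuksin \cite{Kuk}, Wayne \cite{Way} and Craig--Wayne \cite{CW}. On flat tori,
periodic and quasiperiodic solutions were constructed by Bourgain
\cite{Bo95,Bo98}, Eliasson--Kuksin \cite{EK} and Berti--Bolle \cite{BB}, among
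others. The results closest to ours are those on periodic solutions on Zoll
manifolds \cite{BBP} and on Lie groups and homogeneous spaces \cite{BP}; see
\cite{BCP,GP} for quasiperiodic solutions. All of them use precise information
on the spectrum and on products of eigenfunctions. On general domains, Baldi
\cite{Bal} found periodic solutions of the forced Kirchhoff equation, whose
linearization is essentially diagonal in the eigenbasis. On general compact
manifolds, almost global existence of small solutions is proved in
\cite{BBGI}. On the linear side, the $\langle t\rangle^\epsilon$ bounds on
Sobolev norms of \cite{Bo99,Del,MR,BGMR,BLM,BL} rely on gaps or on
integrability. Localization for the kicked rotor \cite{Bo02,SW} is a related
linear phenomenon, but there the eigenvalues are explicit.

We use several known devices. The Newton scheme with growing truncations
comes from \cite{CW,Bo95}, and the monotonicity of eigenvalues in the
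frequency is used as in \cite{BBP,BB}. Replacing a Diophantine condition by
an approximate solution of high order is classical in finite dimensional KAM
theory. Iterated resolvent identities and averaged bounds on resolvents come
from the theory of Anderson localization; Lemma \ref{log} is a logarithmic
form of the weak $L^1$ bound used in \cite{AENSS}. Lemma \ref{poisson} is a
standard type of estimate in metric Diophantine approximation.

We do not treat tori with more frequencies, linear stability, or the Laplacian
in dimension three.

\section{Main results}

\subsection{The abstract setting}
Let $(M,dx)$ be a $\sigma$-finite measure space.

\medskip\noindent
{\bf Assumption I:} $A$ is selfadjoint on $L^2(M)$, commutes with complex
conjugation, is bounded below and has compact resolvent. Moreover
\begin{itemize}
\item[(i)] its domain $D(A)$, with the graph norm, embeds continuously in
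$L^\infty(M)$;
\item[(ii)] its eigenvalues, repeated with multiplicity, satisfy \eqref{weyl}.
\end{itemize}

\noindent
{\bf Assumption II:} $g(x,r)=\sum_{m\ge1}a_m(x)r^m$, where the $a_m$ are real
and $\|a_m\|_{L^\infty}\le C^m$.

\subsection{Schr\"odinger equations}

{\bf Assumption A:} $E_-<E_+$ are simple eigenvalues of $A$, with real
normalized eigenfunctions $\phi_\pm$. One has
\[
E_-+m(E_+-E_-)\notin\spec A\ ,\qquad\forall m\in\Z\setminus\{0,1\}\ ,
\]
and the following matrix is invertible:
\begin{equation}\label{twist}
\bA:=\begin{pmatrix}\int a_1\phi_-^4&2\int a_1\phi_-^2\phi_+^2\\[2pt]
2\int a_1\phi_-^2\phi_+^2&\int a_1\phi_+^4\end{pmatrix}\ .
\end{equation}

\begin{theorem}\label{thS}
Under Assumptions I, II and A, there is $C$ such that the following holds for
all small $\eps>0$. For every $\xi=(\xi_-,\xi_+)\in[1,2]^2$ outside a set of
measure at most $C\eps$, equation \eqref{NLS} has a solution
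\[
\psi(t)=\Psi(\omega_-t,\omega_+t)\ ,\qquad
\omega_\pm=E_\pm+\eps^2(\bA\xi)_\pm\ ,
\]
with $\Psi\in C^\infty(\T^2;D(A))$ and
\[
\sup_{\theta\in\T^2}\Big\|\Psi(\theta)-\eps\sum_\pm\sqrt{\xi_\pm}\,
\phi_\pm e^{-\im\theta_\pm}\Big\|_{D(A)}\le C\eps^3\ .
\]
\end{theorem}

\subsection{Wave equations}

{\bf Assumption A$'$:} $E>0$ is a simple eigenvalue of $A$, with real
normalized eigenfunction $\phi$. One has $k^2E\notin\spec A$ for all odd
$k\ge3$, and $b:=\int a_1\phi^4\ne0$.

\begin{theorem}\label{thW}
Under Assumptions I, II and A$'$, there is $C$ such that the following holds
for all small $\eps>0$. For every $\xi\in[1,2]$ outside a set of measure at
most $C\eps$, equation \eqref{NLW} has a real solution
\[
u(t)=U(\omega t)\ ,\qquad\omega^2=E+3b\eps^2\xi\ ,
\]
with $U\in C^\infty(\T;D(A))$ and
$\sup_\theta\|U(\theta)-2\eps\sqrt\xi\,\phi\cos\theta\|_{D(A)}\le C\eps^3$.
\end{theorem}

\begin{remark}
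No Diophantine condition is imposed on the linear frequencies, and the proof
uses only finitely many of the nonresonance conditions.
\end{remark}

\subsection{Applications}

\begin{corollary}[Surfaces, planar domains and plates]\label{surf}
Let $q\in L^\infty(M)$ be real. Assumption I holds, and so Theorems
\ref{thS} and \ref{thW} apply, in each of the following cases:
\begin{itemize}
\item[(i)] $M$ is a closed Riemannian surface and $A=-\Delta+q$;
\item[(ii)] $M\subset\R^2$ is bounded and open, and $A=-\Delta+q$ with
Dirichlet conditions;
\item[(iii)] $M$ is a closed manifold of dimension at most $4$ and
$A=\Delta^2+q$.
\end{itemize}
If $q$, $g$ and the boundary are smooth, the solutions are bounded in every
$H^r(M)$, uniformly for $t\in\R$.
\end{corollary}

\begin{corollary}[Membranes of any shape]\label{drum}
Let $M\subset\R^2$ be bounded, open and connected, with first Dirichlet
eigenvalue $\lambda$. For all $m>-\lambda$ outside a countable set, the
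equation
\[
u_{tt}-\Delta u+mu\pm u^3=0\ ,\qquad u|_{\partial M}=0\ ,
\]
has small nonconstant periodic solutions for a set of frequencies which has
one-sided Lebesgue density $1$ at $\sqrt{\lambda+m}$.
\end{corollary}

\begin{remark}
The Dirichlet eigenvalues of a generic smooth domain are simple and
rationally independent \cite{PS}. This gives the nonresonance condition of
Assumption A for every pair of modes. For the cubic equation, $a_1=\pm1$, the
twist condition reads
$\int\phi_-^4\int\phi_+^4\ne4(\int\phi_-^2\phi_+^2)^2$.
\end{remark}

\section{Proofs of the abstract theorems}

\subsection{Scheme of the proof}

We treat \eqref{NLS} and \eqref{NLW} together, and call them case S and
case W. The unknown is a series $u(\theta)=\sum_ku_ke^{\im k\theta}$, where
$k$ always runs over the \emph{odd} integers. We set
$\check u(\theta)=u(-\theta)$, and call $u$ \emph{real} if all the $u_k$ are
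real valued. In case W all spaces are restricted to series with $u=\check u$.
We use the norms
\[
\|u\|_s=\sum_k(1+|k|)^s\|u_k\|_{D(A)}\ ,\quad
|u|=\sum_k\|u_k\|_{L^2}\ ,\quad
\|u\|^2=\sum_k\|u_k\|_{L^2}^2\ .
\]
Operator norms refer to the last one. We denote by $\Pi_N$ the projector on
$|k|\le N$, and put $\Pi_{>N}=1-\Pi_N$.

Let $\cN(u)=g(x,u\check u)u$. By Assumptions I(i) and II, $\cN$ is
holomorphic from a small ball for $\|\cdot\|_0$ to the space with norm
$|\cdot|$. The same is true, with the same bounds, if the two norms are given
a common submultiplicative even weight in $k$. We shall solve
\begin{equation}\label{F}
F(u):=Du+\cN(u)=0\ ,\qquad(Du)_k=(A-e_k)u_k\ ,
\end{equation}
where
\[
e_k=\nu+\mu k\quad\text{(case S)}\ ,\qquad e_k=\mu k^2\quad\text{(case W)}\ .
\]
A real solution of \eqref{F} gives the solution
$\sum_ku_ke^{-\im(\nu+\mu k)t}$ of \eqref{NLS}, with $\omega_\pm=\nu\pm\mu$,
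or the real solution $u(\sqrt\mu\,t)$ of \eqref{NLW}.

In case W put $\phi_\pm=\phi$, $E_\pm=E$, $\xi_\pm=\xi$, and define $\bA$ by
\eqref{twist}. In both cases the frequencies in the theorems are then given
by $e_{\pm1}=E_\pm+\eps^2(\bA\xi)_\pm$. In case S we fix $\nu$. We let $\mu$
vary in the compact interval $I$ on which $\xi=\xi(\mu)\in[1,2]^2$. On $I$
one has $\mu=\bar\mu+O(\eps^2)$, where $\bar\mu>0$ equals $(E_+-E_-)/2$ in
case S and $E$ in case W. Let $Z$ be the space of the series
$\sum_\pm z_\pm\phi_\pm e^{\pm\im\theta}$ (with $z_+=z_-$ in case W), let
$\Pi_Z$ be the orthogonal projector on it, and put
$v(\mu)=\sum_\pm\sqrt{\xi_\pm}\,\phi_\pm e^{\pm\im\theta}$.

We fix the numbers
\[
s=10^5\ ,\qquad\sigma=s+200\ ,\qquad k_0=300\,\sigma\ .
\]
The constants $C,c$ do not depend on $\eps,\nu,\mu$ or on the scale $N$. We
always assume that $\eps$ is small enough and that $N\ge\eps^{-1}$.

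\begin{lemma}\label{approx}
There is a map $u_0=\Pi_{k_0}u_0$, holomorphic in $\mu$ on the complex
$c\eps^2$-neighbourhood of $I$ and real for real $\mu$, such that
\[
\|u_0-\eps v\|_s\le C\eps^3\ ,\qquad\|\partial_\mu u_0\|_0\le C\eps^{-1}\ ,
\qquad|F(u_0)|\le C\eps^{k_0+1}\ .
\]
\end{lemma}
\begin{proof}
We solve $\Pi_{k_0}F(u)=0$ with $u=\Pi_{k_0}u$. By nonresonance, $D$ is
invertible on the complement of $Z$ in the range of $\Pi_{k_0}$. The
implicit function theorem therefore solves the part of the equation
orthogonal to $Z$, and gives
$u=\sum z_\pm\phi_\pm e^{\pm\im\theta}+O(|z|^3)$, holomorphic in $z$ and in
the frequencies. By induction on $m$, the terms of degree $m$ in $z$ of $u$
and of $\cN(u)$ contain only harmonics $|k|\le m$. Hence
$\Pi_{>k_0}\cN(u)=O(|z|^{k_0+1})$.

With $z=\eps\zeta$ and $\zeta^2:=(\zeta_-^2,\zeta_+^2)$, the equation on $Z$
becomes
\begin{equation}\label{bif}
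\zeta_\pm\big(\bA(\zeta^2-\xi)\big)_\pm+O(\eps^2)=0\ .
\end{equation}
At $\zeta_\pm=\sqrt{\xi_\pm}$ the differential of the main term is the matrix
$2(\sqrt{\xi_i}\,\bA_{ij}\sqrt{\xi_j})$, which is invertible. So \eqref{bif}
has a solution $\zeta_\pm=\sqrt{\xi_\pm}+O(\eps^2)$, holomorphic for $\xi$ in
a fixed complex neighbourhood of $[1,2]^2$. The bound on $\partial_\mu u_0$
follows from Cauchy's estimate.
\end{proof}

We call \emph{admissible} a real $C^1$ family $u(\mu)$, $\mu\in I$, such that
\[
\|u-u_0\|_s+\|\partial_\mu(u-u_0)\|_0\le\eps^3\ .
\]
The linearization of $F$ at $u$ is $L=D+V$, with
\[
(Vh)_k=\sum_{k'}(T_{k-k'}+S_{k+k'})h_{k'}\ .
\]
Here $T_l=T_{-l}$ and $S_l$, for even $l$, are the Fourier coefficients of
$T=g+u\check u\,\partial_rg$ and $S=u^2\partial_rg$, with $g$ evaluated at
$r=u\check u$. In case W we replace $(T,S)$ by $(T+S,0)$, which does not
change $V$. For an admissible family the coefficients are real functions on
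$M$, so $L$ is selfadjoint, and
\begin{align}
\sum_l(1+|l|)^s\big(\|T_l\|_\infty+\|S_l\|_\infty\big)&\le C\eps^2\ ,
\label{T1}\\
\sum_l\big(\|\partial_\mu T_l\|_\infty+\|\partial_\mu S_l\|_\infty\big)
&\le\Lambda\ ,\label{T2}
\end{align}
where $\Lambda$ is a constant. Let $L_N$ be the operator
$\Pi_{4N}L\Pi_{4N}$ on the range of $\Pi_{4N}$. The core of the paper is the
following linear estimate.

\begin{proposition}\label{lin}
Let $u$ be admissible and let $N\ge\eps^{-1}$ be an integer. For all
$\mu\in I$ outside a set of measure at most $CN^{-1/100}$, the operator $L_N$
is invertible and
\begin{equation}\label{good}
\|L_N^{-1}\|\le N^4\ ,\qquad\|\Pi_{>3N}L_N^{-1}\Pi_N\|\le N^{-40}\ .
\end{equation}
\end{proposition}

It follows at once from Lemmas \ref{wegner}, \ref{cross}, \ref{barW} and
\ref{barS} below. In Section \ref{iter} we show that \eqref{good} suffices
to solve \eqref{F}.

\subsection{Invertibility of the truncated operator}

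\begin{lemma}\label{wegner}
One has $\|L_N^{-1}\|\le N^4$ outside a set of $\mu$ of measure at most $C/N$.
\end{lemma}
\begin{proof}
Fix $k_1\ge\Lambda+3$. Call \emph{low} the sites $k\le k_1$ in case S, and the
sites $|k|\le k_1$ in case W. At the other sites $\partial_\mu e_k\ge k_1$.

Let $L_Nh=\lambda h$ with $\|h\|=1$ and $|\lambda|\le\eps^4$. Write
$h=h_Z+h_\flat+h_\sharp$, where $h_Z=\Pi_Zh$, $h_\flat$ is the rest of the
low part, and $h_\sharp$ is supported on the other sites. By \eqref{T1},
$\|Dh\|\le C\eps^2$. On the low sites and orthogonally to $Z$ we have
$|A-e_k|\ge c(1+|k|)$. This follows from nonresonance for finitely many $k$,
and from the lower bound on $A$ for the large negative $k$ of case S. Hence
$\|(1+|k|)h_\flat\|\le C\eps^2$.

Up to $O(\eps^4)$, $V$ is the differential of the cubic term at $\eps v$,
which maps $Z$ to the harmonics $|k|\le3$. So
$\Pi_ZV(h_\flat+h_\sharp)=O(\eps^4)$, and therefore $\Pi_ZLh_Z=O(\eps^4)$. On
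the other hand $\eps^{-2}\Pi_ZL\Pi_Z$ is, up to $O(\eps^2)$, the invertible
differential of \eqref{bif}. Thus $h_Z=O(\eps^2)$. By \eqref{T2},
\[
\langle\partial_\mu L_N\,h,h\rangle\le-k_1\|h_\sharp\|^2
+\|(1+|k|)(h_Z+h_\flat)\|^2+\Lambda\le-1\ .
\]

The ordered eigenvalues $\lambda_i(L_N)$ are Lipschitz functions of $\mu$.
Where one of them is differentiable, its derivative equals
$\langle\partial_\mu L_Nh,h\rangle$ for some unit eigenvector $h$ (see
\cite[Ch.~II, \S5]{Kato}). So the derivative is at most $-1$ almost
everywhere on the set where $|\lambda_i(L_N)|<N^{-4}$, and this set has
measure at most $2N^{-4}$. Finally $L_N\ge\bigoplus_{|k|\le4N}(A-CN^2)$. By
\eqref{weyl}, the set is empty except for at most $CN^3$ indices $i$.
\end{proof}

\subsection{Barriers}
Put
\[
R=\lceil N^{1/1000}\rceil\ ,\quad J=\lceil50\log N\rceil\ ,\quad
\ell=JR\ ,\quad\rho=N^{-1/50}\ .
\]
Let $T^R$ and $V^R$ be the operators obtained by keeping only the
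coefficients with $|l|\le R$. They couple $k$ and $k'$ only if
$\big||k|-|k'|\big|\le R$. By \eqref{T1}, $\|V-V^R\|\le N^{-100}$.

For an odd $k_*$ with $2N<k_*-\ell$ and $k_*+\ell<3N$, let
$B_+=\{k:|k-k_*|\le\ell\}$. Let $L_+$ be the compression of $D+T^R$ to
$\ell^2(B_+;L^2(M))$. Let $w$ be the multiplication by
$e^{-||k|-k_*|/R}$, and put $\|X\|_w=\|wXw^{-1}\|$.

\begin{definition}
We say that $k_*$ is a \emph{barrier} if $L_+$ is invertible and
$\|L_+^{-1}\|_w\le N^{1/10}$.
\end{definition}

We shall use that $w$ changes by a factor at most $e$ over a distance $R$,
and that, by the Neumann series,
\begin{equation}\label{neu}
\|X^{-1}\|_w\le K\ ,\quad\|Y\|_w\le\frac1{2K}\quad\Longrightarrow\quad
\|(X+Y)^{-1}\|_w\le2K\ .
\end{equation}

\begin{lemma}\label{cross}
If $\|L_N^{-1}\|\le N^4$ and there is a barrier, then \eqref{good} holds.
\end{lemma}
\begin{proof}
Let $B=B_+\cup(-B_+)$, let $\chi$ be the projector on $B$, and let
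$L_B=\chi(D+V^R)\chi$. We claim that $\|L_B^{-1}\|_w\le N$. In case W, $L_B$
is $L_+$ together with its mirror image. In case S one has $D\ge cN$ on
$-B_+$. So the diagonal block of $L_B$ on $-B_+$ has an inverse of $w$-norm at
most $C/N$. The off-diagonal blocks have $w$-norm at most $1$. Since
$N^{1/10}\cdot C/N$ is small, the claim follows by taking a Schur complement.

Let $r=\Pi_Nr$ have norm $1$ and let $h=L_N^{-1}r$, so that $\|h\|\le N^4$.
Since $\chi r=0$,
\[
L_B\chi h=-\chi(V-V^R)h-\chi V^R(1-\chi)h\ .
\]
The last term is supported where $w\le e^{1-J}\le eN^{-50}$. Therefore
$\|w\chi h\|\le CN^{-45}$. Next,
\[
L_N\Pi_{>k_*}h=\Pi_{4N}[V,\Pi_{>k_*}]h\ .
\]
The commutator $[V^R,\Pi_{>k_*}]$ involves only sites where $w\ge e^{-1}$.
So the right hand side has norm at most $CN^{-45}$, and
$\|\Pi_{>k_*}h\|\le CN^{-41}\le N^{-40}$.
\end{proof}

To find barriers, we divide $I$ into at most $N^{1/5}$ equal \emph{cells} of
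length at most $N^{-1/5}$. If there is more than one cell, we take their
length to be at least $N^{-1/5}/2$. In each cell we choose a point $\mu_0$
and \emph{freeze} the coefficients $T_l$ at that point. By \eqref{T2},
\begin{equation}\label{freeze}
\|T^R(\mu)-T^R(\mu_0)\|_w\le CN^{-1/5}\quad\text{on the cell.}
\end{equation}

\paragraph{The wave equation.}

\begin{lemma}\label{barW}
In case W there is a barrier for all $\mu\in I$ outside a set of measure at
most $CN^{-1/100}$.
\end{lemma}
\begin{proof}
On each cell we use the frozen coefficients, and put $\tilde A=A+T_0$. Its
eigenvalues $\tilde\lambda_i$ satisfy $|\tilde\lambda_i-\lambda_i|\le1$. Let
$\varphi_i$ be an orthonormal eigenbasis. Let $\Delta_k=\tilde A-\mu k^2$,
and let $P_k$ be the spectral projector on $|\Delta_k|\le\rho^{-3}$. We say
that a site $k\in[2N,3N]$ is \emph{bad} for $\mu$ if
\begin{itemize}
\item[(a)] $\dist(0,\spec\Delta_k)<\rho$, or
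\item[(b)] $\|P_kT_lP_{k-l}\|>\rho^2$ for some $l$ with $0<|l|\le R$.
\end{itemize}
We estimate the integral over $I$ of the number of bad sites.

For (a), fix $k$. On a cell $I'$, the index $i$ can contribute only if
$\dist(\lambda_i,k^2I')\le2$. This happens for at most three cells, and by
\eqref{weyl} for at most $CN^2$ indices. Each contribution has measure at most
$2\rho/k^2$. Summing over $k$ gives $C\rho N$.

For (b), fix a cell, $l\neq0$, and two indices $i,i'$. Suppose that
$\varphi_i\in\operatorname{Ran}P_k$ and
$\varphi_{i'}\in\operatorname{Ran}P_{k-l}$. The first condition confines
$\mu$ to an interval of length $C\rho^{-3}N^{-2}$. The two conditions together
give
\[
\tilde\lambda_{i'}/\tilde\lambda_i=(1-l/k)^2+O(\rho^{-3}N^{-2})\ .
\]
The function $k\mapsto(1-l/k)^2$ is monotone on $[2N,3N]$, with derivative of
modulus at least $cN^{-2}$. So at most $C\rho^{-3}$ values of $k$ are
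possible. By Bessel's inequality and \eqref{weyl},
\[
\sum_k\int_{I'}\|P_kT_lP_{k-l}\|_{HS}^2\,d\mu\le
C\rho^{-6}N^{-2}\sum_{\tilde\lambda_i\le CN^2}\sum_{i'}
|\langle\varphi_i,T_l\varphi_{i'}\rangle|^2\le C\rho^{-6}\ .
\]
We apply Chebyshev's inequality and sum over $l$ and over the cells. The
contribution of (b) is at most $CRN^{1/5}\rho^{-10}\le\rho N$.

Thus, outside a set of $\mu$ of measure $C\rho\ell\le CN^{-1/100}$, there are
fewer than $N/(10\ell)$ bad sites. For such $\mu$ some interval $B_+$ contains
no bad site. For $k\neq k-l$ in $B_+$ with $|l|\le R$, split $T_l$ by means
of $P_k$ and $P_{k-l}$. Since $\|T_l\|\le1$, we get
\[
\big\||\Delta_k|^{-1/2}T_l|\Delta_{k-l}|^{-1/2}\big\|\le
\rho^{-1}\rho^2+2\rho^{3/2}\rho^{-1/2}=3\rho\ .
\]
The frozen version of $L_+$ is $\Delta+T'$, where $\Delta=\bigoplus\Delta_k$
and $T'$ is the off-diagonal part. We have just shown that
$\||\Delta|^{-1/2}T'|\Delta|^{-1/2}\|_w\le CR\rho\le1/2$. Hence
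$\|(\Delta+T')^{-1}\|_w\le2/\rho$. By \eqref{neu} and \eqref{freeze},
$\|L_+^{-1}\|_w\le4/\rho\le N^{1/10}$.
\end{proof}

\paragraph{The Schr\"odinger equation.}

\begin{lemma}\label{barS}
In case S there is a barrier for all $\mu\in I$ outside a set of measure at
most $CN^{-1/100}$.
\end{lemma}
\begin{proof}
Fix a cell, and write $k=k_*+m$ with $m$ even and $|m|\le\ell$. On these sites
consider the selfadjoint operator
\[
H=H_0+T^R(\mu_0)\ ,\qquad H_0=\bigoplus_m(A-\nu-\mu_0m)\ .
\]
Neither $H$ nor the weight $w=e^{-|m|/R}$ depends on $k_*$. By
\eqref{freeze},
\begin{equation}\label{model}
\|L_+-(H-\mu k_*)\|_w\le C\ell N^{-1/5}\ .
\end{equation}
Let $G(y)=(H-y)^{-1}$, let $\cY=[2.2\,\bar\mu N,\,2.8\,\bar\mu N]$, and put
\[
\cG=\{y\in\cY\setminus\spec H:\ \|G(y)\|_w\le N^{1/100}\}\ .
\]
We first prove that $|\cG|\ge|\cY|/2$.

\smallskip\noindent
\emph{Step 1: a product bound.} Let $\chi_j$ be the projector on
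$jR\le m<(j+1)R$, for $|j|\le J$. Let $\Theta_j$ be the projector on
$m\ge jR$, and let $K_j=[H,\Theta_j]$. Since $T^R$ has range $R$, one has
$K_j=K_j\Theta_{j-1}$. If $X=X\Theta_j$ and $i<j$, then
\[
XG\chi_i=X[\Theta_j,G]\chi_i=XGK_jG\chi_i\ .
\]
Iterating this identity, we find for $i<j$
\begin{equation}\label{chain}
\chi_jG\chi_i=\chi_j\,GK_j\,GK_{j-1}\cdots GK_{i+1}\,G\chi_i\ .
\end{equation}
Let $\gamma_j$ be the multiplication by $\eps(1+|m-jR|)^{-1}$. The entry
$(m,m')$ of $K_j$ vanishes unless $m$ and $m'$ lie on opposite sides of $jR$,
and then $|m-jR|$ and $|m'-jR|$ are at most $|m-m'|$. So \eqref{T1} gives
$\|\gamma_j^{-1}K_j\gamma_j^{-1}\|\le C_0$, for a constant $C_0$. Put
\[
\Gamma_j=\gamma_j+\gamma_{j+1}\ ,\qquad\eta_j(y)=\|\Gamma_jG(y)\Gamma_j\|\ ,
\qquad C_1=eC_0\ .
\]
Since $\|\gamma_{j+1}G\gamma_j\|\le\eta_j$, formula \eqref{chain} gives
\[
e^{j-i}\|\chi_jG\chi_i\|\le C\|G\|^2\prod_{i<p<j}C_1\eta_p\ .
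\]
The blocks with $i>j$ are the adjoints of these. Summing over all the blocks,
\begin{equation}\label{prod}
\|G\|_w\le CJ^2(1+\|G\|)^2\exp\Big(\sum_{|j|\le J}\log^+(C_1\eta_j)\Big)\ .
\end{equation}

\smallskip\noindent
\emph{Step 2: the average over $y$.} For $n\in\Z$ let $Q_n$ be the spectral
projector of $H$ on $[n-1,n+2]$. For $y\in[n,n+1]$ one has
$\|G(y)(1-Q_n)\|\le1$. So, with $X=Q_n\Gamma_j$,
\[
C_1\eta_j(y)\le\tfrac12+C_1\|X^*G(y)X\|\ .
\]
Since $\frac12+t\le1+t^2$, Lemma \ref{log} gives
\[
\int_n^{n+1}\log^+(C_1\eta_j)\,dy\le2\pi C_1\tr(\Gamma_jQ_n\Gamma_j)\ .
\]
We sum over the $n$ for which $[n,n+1]$ meets $\cY$. As $H\ge-N$, we have
$\sum Q_n\le CN^2(H+2N)^{-2}$. By the resolvent identity and \eqref{weyl},
\[
\|(H+2N)^{-1}\Gamma_j\|_{HS}^2\le C\|(H_0+2N)^{-1}\Gamma_j\|_{HS}^2
\le C\sum_m\Gamma_j(m)^2\sum_i\frac1{(\lambda_i+N)^2}\le\frac{C\eps^2}N\ .
\]
Therefore $\int_\cY\log^+(C_1\eta_j)\,dy\le C\eps^2N$. By Markov's
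inequality, outside a quarter of $\cY$ the sum in \eqref{prod} is at most
$C\eps^2J\le10^{-3}\log N$.

By \eqref{weyl}, $H$ has at most $C\ell N$ eigenvalues within distance $1$ of
$\cY$. So $\|G\|\le C\ell$ outside another quarter of $\cY$. On the remaining
half, \eqref{prod} gives $\|G\|_w\le CJ^2\ell^2N^{1/1000}\le N^{1/100}$. This
proves that $|\cG|\ge|\cY|/2$.

\smallskip\noindent
\emph{Step 3: the progression $\mu k_*$ meets $\cG$.} By Lemma
\ref{poisson}, outside a set of $\mu$ of measure $C\rho^{-1}N^{-1/2}$ there
are an odd $k_*$ and $y\in\cG$ with $|\mu k_*-y|\le\rho$. For $\mu$ in the
cell, this $k_*$ lies in $[2.1N,2.9N]$, and by \eqref{model}
\[
\|L_+-(H-y)\|_w\le\rho+C\ell N^{-1/5}\le\tfrac12N^{-1/100}\ .
\]
By \eqref{neu}, $k_*$ is a barrier. Summing over the cells, the exceptional
set has measure at most $CN^{1/5+1/50-1/2}\le CN^{-1/100}$.
\end{proof}

\subsection{The iterative lemma}\label{iter}
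Define
\[
N_0=\lfloor\eps^{-300}\rfloor\ ,\qquad
N_{n+1}=\lceil N_n(\log N_n)^3\rceil\ ,\qquad
\delta_n=N_0^{-\sigma}\prod_{j<n}N_j^{-1}\ .
\]
For small $\eps$, these numbers satisfy
\begin{equation}\label{delta}
\delta_n\le N_n^{-\sigma}\ ,\qquad
\delta_{n+1}\ge e^{-C(\log N_n)^2}\ ,\qquad
\sum_nN_n^p\delta_n<\infty\quad\forall p\ .
\end{equation}
The first and the third follow from $N_{n+1}/N_n\le2(\log N_n)^3$, and the
second from $n\le\log N_n$.

\begin{lemma}\label{newton}
There are compact sets $I=\cC_0\supset\cC_1\supset\dots$, with
$|\cC_n\setminus\cC_{n+1}|\le CN_n^{-1/100}$, and maps $h_n=\Pi_{4N_n}h_n$,
holomorphic on
\[
\cU_{n+1}=\{\mu\in\mathbb C:\ \dist(\mu,\cC_{n+1})<N_n^{-60}\}
\]
and real for real $\mu$, such that $u_{n+1}=u_n+h_n$ satisfies on $\cU_{n+1}$
\begin{equation}\label{ind}
\|h_n\|_0\le N_n^7\delta_n\ ,\qquad|F(u_{n+1})|\le\delta_{n+1}\ .
\end{equation}
\end{lemma}
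\begin{proof}
By Lemma \ref{approx} and the choice of $k_0$, we have $|F(u_0)|\le\delta_0$.
Suppose that $h_j$ has been constructed for $j<n$, and write $N=N_n$.

\smallskip\noindent
\emph{The parameters.} By \eqref{delta} and \eqref{ind},
$\|h_j\|_s\le N_j^{-100}$. Cauchy's estimate gives
$\|\partial_\mu h_j\|_0\le2N_j^{-40}$ within distance $\frac12N_j^{-60}$ of
$\cC_{j+1}$. Choose smooth functions $\vartheta_j:\R\to[0,1]$, equal to $1$
on $\cC_{j+1}$ and supported within that distance of it, with
$|\vartheta_j'|\le CN_j^{60}$. Then $u_0+\sum_{j<n}\vartheta_jh_j$ is
admissible and equals $u_n$ on $\cC_n$.

Let $\cC_{n+1}$ be the set of $\mu\in\cC_n$ for which the linearization at
$u_n(\mu)$ satisfies \eqref{good}. This set is closed, and Proposition
\ref{lin} gives the measure estimate. For $\mu\in\cU_{n+1}$, the operator
$L_N$ differs by at most $CN^{2-60}$ from its value at the nearest point of
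$\cC_{n+1}$. So \eqref{good} holds on $\cU_{n+1}$, with the right hand sides
doubled. The bound \eqref{T1} also holds there.

\smallskip\noindent
\emph{The correction.} Put $h=h_n=-L_N^{-1}\Pi_NF(u_n)$. It is holomorphic,
and real for real $\mu$. We have $\|h\|\le2N^4\delta_n$, and the equation for
$h$ gives $\|Ah\|\le CN^6\delta_n$. Since $h$ has $O(N)$ harmonics,
$\|h\|_0\le N^7\delta_n$. By Taylor's formula,
\[
F(u_n+h)=\Pi_{>N}\cN(u_n)+\Pi_{>4N}Vh+O(\|h\|_0^2)\ .
\]
The last term is at most $CN^{14}\delta_n^2$. By \eqref{T1} and the second
bound in \eqref{good},
\[
|\Pi_{>4N}Vh|\le C|\Pi_{>3N}h|+CN^{-s}|h|\le N^{-39}\delta_n\ .
\]
For the first term, $u_n$ contains only harmonics $|k|\le d$, where $d=k_0$ if
$n=0$ and $d=4N_{n-1}$ otherwise. In both cases $N/d\ge\frac18(\log N)^3$.
With the weight $e^{|k|/d}$, the norm of $u_n$ is still at most $C\eps$. Hence
\[
|\Pi_{>N}\cN(u_n)|\le e^{-N/d}\le e^{-(\log N)^3/8}\ .
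\]
By \eqref{delta}, each of the three terms is at most $\delta_{n+1}/3$.
\end{proof}

\subsection{Proof of Theorems \ref{thS} and \ref{thW}}
Let $\cC=\bigcap_n\cC_n$. Then
\[
|I\setminus\cC|\le C\sum_nN_n^{-1/100}\le C\eps^3\ .
\]
For $\mu\in\cC$, by \eqref{delta} and \eqref{ind}, the sequence $u_n$
converges in every norm $\|\cdot\|_p$. Its limit $u$ is a real solution of
\eqref{F}, and $\|u-\eps v\|_0\le C\eps^3$.

In case W, the interval $I$ has length $3|b|\eps^2$. Theorem \ref{thW} follows
with $U=u$.

In case S we take
\[
\Psi(\theta_-,\theta_+)=\sum_ku_k\exp\Big(-\im\frac{1-k}2\theta_-
-\im\frac{1+k}2\theta_+\Big)\ .
\]
The set of $\xi$ for which the conclusion of Theorem \ref{thS} holds is
Lebesgue measurable, being the projection of a closed subset of the Polish
space $[1,2]^2\times C^\infty(\T^2;D(A))$. Our estimates are uniform in $\nu$,
which ranges over an interval of length $O(\eps^2)$. By Fubini's theorem, the
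excluded $(\nu,\mu)$ have measure $O(\eps^5)$. The Jacobian of
$\xi\mapsto(\nu,\mu)$ is a nonzero constant times $\eps^4$, so the excluded
$\xi$ have measure $O(\eps)$. \qed

\section{Applications}

\begin{proof}[Proof of Corollary \ref{surf}]
The bounded potential $q$ changes neither the domain nor the validity of
\eqref{weyl}. In cases (i) and (iii) the domain is $H^2(M)$, respectively
$H^4(M)$, and embeds in $L^\infty$. The bound \eqref{weyl} follows from
Weyl's law.

In case (ii), \eqref{weyl} follows from the min-max principle, by comparison
with a square containing $M$. The Dirichlet heat kernel is dominated by that
of the plane, so $\|e^{t\Delta}\|_{L^2\to L^\infty}\le Ct^{-1/2}$.
Integrating against $e^{-t}dt$ shows that $(1-\Delta)^{-1}$ maps $L^2$
boundedly into $L^\infty$.

Finally, let the data be smooth, and suppose that
$U\in C^\infty(\T;H^r)$ with $D(A)$ embedded in $H^r$ or $r$ larger, and
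$H^r$ an algebra. The equation gives $AU\in C^\infty(\T;H^r)$, and elliptic
regularity gives $U\in C^\infty(\T;H^{r+2})$. We start from $r=2$, or from
$r=4$ in case (iii), and conclude by induction. The same argument applies to
$\Psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{drum}]
Take $A=-\Delta+m$ and $E=\lambda+m$. This eigenvalue is simple because $M$ is
connected, and $b=\pm\int\phi^4\ne0$. For each odd $k\ge3$ and each Dirichlet
eigenvalue $\lambda'$, the relation $k^2(\lambda+m)=\lambda'+m$ holds for
just one $m$. So Assumption A$'$ holds for $m$ outside a countable set. We
conclude by applying Theorem \ref{thW} with $\eps^2=2^{-j}$, for all large $j$.
\end{proof}

\appendix
\section{Two technical lemmas}

\begin{lemma}\label{log}
Let $H$ be selfadjoint and let $X$ be an operator of finite rank. For every
$a>0$,
\[
\int_\R\log\big(1+a^2\|X^*(H-y)^{-1}X\|^2\big)\,dy\le2\pi a\tr X^*X\ ,
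\]
provided $H$ has discrete spectrum.
\end{lemma}
\begin{proof}
Put $\Phi(z)=aX^*(H-z)^{-1}X$, seen as a matrix on the range of $X^*$. For
$\operatorname{Im}z>0$ its imaginary part is nonnegative, so all the singular
values of $1-\im\Phi(z)$ are at least $1$. Hence
$f(z)=\log|\det(1-\im\Phi(z))|$ is harmonic and nonnegative in the upper half
plane. Moreover $tf(\im t)\to a\tr X^*X$ as $t\to+\infty$. The Poisson
representation of nonnegative harmonic functions gives
$\int_\R f(y)\,dy\le\pi a\tr X^*X$. For real $y\notin\spec H$ the matrix
$\Phi(y)$ is selfadjoint, so
$2f(y)=\log\det(1+\Phi(y)^2)\ge\log(1+\|\Phi(y)\|^2)$.
\end{proof}

\begin{lemma}\label{poisson}
Let $\cG\subset\R$ be bounded and measurable with $|\cG|>0$, and let
$0<\rho\le1$. The set of $\mu\in[\bar\mu/2,2\bar\mu]$ such that
$\dist(\mu k,\cG)>\rho$ for every odd $k$ has measure at most
$C\rho^{-1}|\cG|^{-1/2}$, where $C$ depends only on $\bar\mu$.
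\end{lemma}
\begin{proof}
Let $f$ be the convolution of the indicator function of $\cG$ with a standard
mollifier supported in $(-\rho,\rho)$. Then $\hat f(0)=|\cG|$ and
$\|f'\|_{L^2}\le C\rho^{-1}|\cG|^{1/2}$. By Poisson summation,
\[
\sum_{k\text{ odd}}f(\mu k)=\frac1{2\mu}\sum_{p\in\Z}(-1)^p\hat f(\pi p/\mu)\ .
\]
On the set under consideration the left hand side vanishes, so there
$|\cG|\le\sum_{p\ne0}|\hat f(\pi p/\mu)|$. A change of variables, the
Cauchy--Schwarz inequality and Plancherel's theorem give
\[
\int_{\bar\mu/2}^{2\bar\mu}|\hat f(\pi p/\mu)|\,d\mu\le
C|p|^{-3/2}\|f'\|_{L^2}\ .
\]
Sum over $p\neq0$ and apply Markov's inequality.
\end{proof}

\end{document}
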